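\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\fH{\mathfrak H}
\def\J{\mathcal J}
\def\N{\mathcal N}
\def\T{\mathcal T}
\def\X{\mathcal X}
\def\Y{\mathcal Y}
\def\bP{\mathbf P}
\def\bZ{\mathbf Z}
\def\al{\alpha}
\def\be{\beta}
\def\de{\delta}
\def\ep{\epsilon}
\def\om{\omega}
\def\Om{\Omega}
\def\lra{\longrightarrow}
\def\TC{\operatorname{TC}}
\def\mult{\operatorname{mult}}
\def\ord{\operatorname{ord}}
\def\dv{\operatorname{div}}

\begin{document}

\title{Tangent Cones and Multiplicities\\ of the Jacobian Locus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We determine the tangent cone, as a cycle, and the multiplicity of the closed Jacobian
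locus in Siegel space at each of its points. The components of the cone are indexed by
hypertrees. At a product of $g$ elliptic curves, the multiplicity is
$2^{g-3}(2g-4)!/(g-1)!$. If $g\ge5$, the tangent cone at such a point is not reduced,
and Poincar\'e's asymptotic period relations do not cut it out even as a set.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{intro_sec}

The Schottky problem asks for a description of the closure $\J_g$ of the set of period
matrices of genus-$g$ curves in the Siegel space~$\fH_g$. Its first-order version, which
goes back to Poincar\'e, is to find the tangent cone of $\J_g$ at a given point.
At the Jacobian of a smooth curve, the answer follows from the local Torelli theorem
of~\cite{OS}. The singularities along products of two Jacobians are studied in
Section~6 of~\cite{H1}. At the other extreme, a matrix $y$ in the tangent cone at
a product of elliptic curves satisfies the asymptotic period relations
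\begin{equation}\label{poincare_e}
\sqrt{y_{ij}y_{jk}y_{kl}y_{li}}\pm\sqrt{y_{ik}y_{kl}y_{lj}y_{ji}}
\pm\sqrt{y_{il}y_{lj}y_{jk}y_{ki}}=0
\end{equation}
for all distinct $i,j,k,l$. They become octic equations when multiplied over the signs.
These relations were found in~\cite{P} for $g=4$ and in~\cite{Fa} for all~$g$; see
also~\cite{I}. They underlie the solution of the weak Schottky problem in~\cite{FGS}.
In~\cite{S}, the tangent cone along the products of elliptic curves is described in terms
of the Grassmannian of lines.

For $g\ge5$, we know of no computation of the multiplicity of $\J_g$ at any product with
three or more factors, and of no list of the components of the tangent cone between
the two extremes above. We find the components, their coefficients, and the multiplicity
at every point; see Theorems~\ref{cone_thm} and~\ref{mult_thm}.

Throughout, $g\ge3$. Every point of $\J_g$ is equivalent under $Sp(2g,\mathbb Z)$ to
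a block-diagonal matrix
$$\Om=\operatorname{diag}(\Om_1,\ldots,\Om_r),$$
where $\Om_i$ is the period matrix of a smooth curve $C_i$ of genus $g_i\ge1$.
We reserve the word hyperelliptic for curves of genus at least~$2$.
We write a tangent vector to $\fH_g$ as a symmetric matrix with entries
$y_{ij}\in\C^{g_i}\otimes\C^{g_j}$, where $i,j\in[r]=\{1,\ldots,r\}$.
Let $Y_i$ be the tangent cone of $\J_{g_i}$ at $\Om_i$ and put $Y=\prod_iY_i$.
By~\cite{OS}, $Y_i$ is irreducible. Its degree is $2^{g_i-3}$ if $C_i$ is hyperelliptic
with $g_i\ge3$, and is $1$ otherwise.

Let $K_i\subset\C^{g_i}$ be the cone over the canonical image of $C_i$, taken with respect
to the normalized differentials. If $B\subset[r]$ and $|B|\ge2$, we denote by
$$Z_B\subset W_B=\bigoplus_{i<j\text{ in }B}\C^{g_i}\otimes\C^{g_j}$$
the closure of the set of tuples
\begin{equation}\label{ZB_e}
y_{ij}=\frac{\xi_i\otimes\xi_j}{(x_i-x_j)^2},
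\qquad\xi_i\in K_i,\quad x_i\in\C\text{ distinct}.
\end{equation}
A {\it hyperforest} on a finite set $S$ is a collection $H$ of subsets of cardinality at
least~$2$, called {\it blocks}, such that the incidence graph on $S\sqcup H$ has no cycles.
It is a {\it hypertree} if this graph is connected. A hypertree on $[r]$ is
{\it admissible} if each $i$ with $g_i=1$ lies in only one block.
For a hyperforest $H$ on~$[r]$, let $Z_H=\prod_{B\in H}Z_B$. We view $Y\times Z_H$ as a set
of symmetric matrices, with $y_{ii}\in Y_i$ and with $y_{ij}=0$ if $i\ne j$ share no block.
We put
$$n(H)=\big|\{i:g_i\ge3\}\big|+\big|\{B\in H:|B|\ge3\}\big|
+\big|\{(i,B):i\in B\in H,~C_i\text{ is hyperelliptic}\}\big|.$$

\begin{thm}
\label{cone_thm}
The irreducible components of the tangent cone of $\J_g$ at $\Om$ are the varieties
$Y\times Z_H$, where $H$ runs over the admissible hypertrees on~$[r]$.
The fundamental cycle of the cone is
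$$[\TC_\Om\J_g]=\sum_H2^{n(H)-1}\,[Y\times Z_H].$$
\end{thm}

Let $p,h\in\Q[[q_0,q_1]]$ be the series with constant term $1$ determined by
\begin{equation}\label{ph_e}
2q_0=2h-p-p^2,\qquad 2q_1=h(p-h).
\end{equation}
We define
$$\Phi=1-\frac{1+p}{2h}-\log h=q_0+2q_1+2q_0^2+10q_0q_1+14q_1^2+\ldots$$
For $g_i\ge2$, let $\mu_i=2^{g_i-1}(g_i-1)$ if $C_i$ is hyperelliptic and
$\mu_i=4(g_i-1)$ if it is not.

\begin{thm}
\label{mult_thm}
Suppose $\ell$ of the curves $C_i$ have genus~$1$ and $m=r-\ell$. If $m=0$,
\begin{equation}\label{diag_e}
\mult_\Om\J_g=2^{g-3}\,\frac{(2g-4)!}{(g-1)!}.
\end{equation}
If $m\ge1$,
\begin{equation}\label{mult_e}
\mult_\Om\J_g=\frac{\prod_{g_i\ge2}\mu_i}{4(g-r)}\cdot
\frac{\partial^{\,r-1}}{\partial q_0^{\,\ell}\,\partial q_1^{\,m-1}}\,
e^{2(g-r)\Phi}\bigg|_{q_0=q_1=0}.
\end{equation}
\end{thm}

\begin{crl}
\label{max_crl}
The number~\eqref{diag_e} is the largest multiplicity of a point of~$\J_g$.
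\end{crl}

By Theorem~\ref{mult_thm}, the multiplicity depends only on the genera $g_i$ and on which
of the curves are hyperelliptic. Both hyperelliptic and non-hyperelliptic curves
degenerate to chains of elliptic curves. Corollary~\ref{max_crl} is thus a consequence
of upper semicontinuity.

For $g=3$, Theorem~\ref{mult_thm} gives $1$ at every point, as it must, since
$\J_3=\fH_3$. The values at the decomposable points for $g=4,5$ are
$$\begin{array}{c|cccc|cccccc}
g_1g_2\ldots&31&22&211&1111&41&32&311&221&2111&11111\\ \hline
\mult&4&4&6&8&6\text{ or }12&16&32&36&68&120
\end{array}$$
with $12$ occurring if the genus-four factor is hyperelliptic.
The entry $8$ is the degree of Poincar\'e's equation.
The next theorem shows how the situation changes after genus four.

\begin{thm}
\label{diag_thm}
Suppose $\Om$ is diagonal, i.e.~$r=g$.\\
(1) A symmetric matrix $y$ lies in $\TC_\Om\J_g$ if and only if the graph with edges
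$\{i,j\}$ such that $y_{ij}\ne0$ has the following properties: every cycle spans a clique,
and for every clique the matrix with off-diagonal entries $1/y_{ij}$ and zero diagonal
has rank at most~$3$.\\
(2) If $g\ge5$, this set is cut out neither by the relations~\eqref{poincare_e}
nor by any collection of polynomials of degree less than~$g$.\\
(3) The scheme $\TC_\Om\J_g$ is generically reduced. It is reduced if and only if $g\le4$.
\end{thm}

By~(3), for $g\ge5$ there is a homogeneous polynomial which vanishes at all points of the
tangent cone, but is not the leading term of any local equation of~$\J_g$.
We do not determine the embedded components.

Theorem~\ref{cone_thm} is proved on a blowup of the moduli space of framed curves,
constructed in Subsection~\ref{blowup_subs}. Only the exceptional divisors
indexed by admissible hypertrees contribute to the tangent cone.
Theorem~\ref{mult_thm} comes from a recursion: the divisor of a single coordinate on
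Poincar\'e's cone is a sum of products of smaller cones of the same kind.
Both theorems are derived in Subsection~\ref{outline_subs} from statements that are
proved, along with Theorem~\ref{diag_thm}, in Section~\ref{pf_sec}.

\section{Preliminaries}
\label{prelim_sec}

\subsection{Poincar\'e's Cones}
\label{cones_subs}

If $S$ is a finite set with $|S|\ge2$, let $P_S^\circ$ be the set of tuples
\begin{equation}\label{PS_e}
y_{ij}=\frac{d_id_j}{(x_i-x_j)^2},\qquad\{i,j\}\subset S,\quad i\ne j,
\end{equation}
with $d_i\in\C^*$ and $x_i\in\C$ distinct. Let $P_S$ be its closure in
$\C^{\binom{|S|}{2}}$.

The space of polynomials in $x$ of degree at most $2$ carries a nondegenerate symmetric
form with $\langle(x-a)^2,(x-b)^2\rangle=(a-b)^2$. Its null vectors are the squares.
The numbers $1/y_{ij}$ are the products of the null vectors $(x-x_i)^2/d_i$.
Every symmetric matrix of rank at most $3$ is a Gram matrix in this space, and finitely
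many nonzero null vectors can be brought to the above form by an isometry. Thus,
\begin{equation}\label{rank_e}
P_S^\circ=\big\{y:~y_{ij}\ne0~\forall\,i\ne j,~~
\text{the zero-diagonal matrix }(1/y_{ij})\text{ has rank}\le3\big\}.
\end{equation}
In particular, $P_S^\circ$ is the part of $P_S$ where no coordinate vanishes.

If $d_i$ is viewed as a tangent vector to $\mathbb P^1$ at $x_i$, the
expression~\eqref{PS_e} is invariant under $PGL_2$. Let $N_S$ be the space of orbits of
such tuples of tangent vectors. For $k\in S$, the substitution $u_i=d_k/(x_i-x_k)$ gives
\begin{equation}\label{u_e}
y_{ij}=\frac{y_{ik}\,y_{jk}}{(u_i-u_j)^2}\qquad\forall\,i,j\in S-\{k\},~i\ne j.
\end{equation}
It identifies $N_S$ with the space of tuples $(y_{ik},u_i)_{i\ne k}$, where
$y_{ik}\in\C^*$ and the $u_i$ are distinct and taken up to a common translation.
Thus, $N_S$ is smooth and irreducible of dimension $2|S|-3$.
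The squares $(u_i-u_j)^2$ determine the $u_i$ up to a translation and a common sign.
The map $N_S\lra P_S^\circ$ is therefore bijective if $|S|=2$, and two-to-one, with fibers
$(x,\pm d)$, if $|S|\ge3$. Accordingly, we define a cycle by
$$\bP_S=[P_S]\quad\text{if }|S|=2,\qquad\quad\bP_S=2[P_S]\quad\text{if }|S|\ge3.$$
It is invariant under the torus $(\C^*)^S$ which rescales the~$d_i$.

Suppose $B\subset[r]$ and $|B|\ge2$. Let $M_B$ be the product of the curves $C_i$ with
$i\in B$ and $g_i\ge2$. Let $L_i\lra M_B$ be the pullback of $TC_i$ if $g_i\ge2$,
and the trivial bundle with fiber $T_0C_i$ if $g_i=1$. The canonical system of $C_i$ has
no base points, so the normalized differentials embed $L_i$ into $M_B\times\C^{g_i}$.
This makes
$$E_B=\bigoplus_{i<j\text{ in }B}L_i\otimes L_j$$
a subbundle of $M_B\times W_B$. By torus invariance, $\bP_B$ determines a cycle on $E_B$
with fiber~$\bP_B$. We denote its pushforward to $W_B$ by~$\bZ_B$.
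A general point of $Z_B$ determines the lines $\C\xi_i$, and hence a point of $M_B$ up to
hyperelliptic involutions. It follows that
\begin{equation}\label{ZBdim_e}
\dim Z_B=2|B|-3+\dim M_B=3(|B|-1)-\big|\{i\in B:g_i=1\}\big|.
\end{equation}
It also follows that $\bZ_B$ is $[Z_B]$ multiplied by $2$ for each hyperelliptic $C_i$ with
$i\in B$, and by a further $2$ if $|B|\ge3$. Thus,
\begin{equation}\label{bZ_e}
2^{n(H)}[Z_H]=2^{|\{i:g_i\ge3\}|}\prod_{B\in H}\bZ_B.
\end{equation}

\subsection{Blowup Construction}
\label{blowup_subs}

A {\it framing} of a curve of compact type is a symplectic basis of its first homology.
We use three known results.

(T1) {\it Torelli theorem}; see Sections~2 and~4 in~\cite{H2}.
The framed stable genus-$g$ curves of compact type form a complex manifold $\T$ of
dimension $3g-3$. The period map $\tau:\T\lra\J_g$ is proper, surjective, and generically
two-to-one. Let $\iota$ be the involution of $\T$ which negates the framing.
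The fiber of $\tau$ through a smooth curve is its $\iota$-orbit.
The fiber $\tau^{-1}(\Om)$ consists of the curves whose components of positive genus are
$C_1,\ldots,C_r$, each with its given framing up to sign. The two signs give
isomorphic framed curves $C_i$ if and only if $C_i$ is elliptic or hyperelliptic.

(T2) {\it Local Torelli theorem}; see~\cite{OS} and Proposition~6.1 in~\cite{H1}.
Let $\tau_i$ be the period map on the Kuranishi space of $C_i$, with a marked point if
$g_i=1$. If $C_i$ is hyperelliptic and $g_i\ge3$, there are coordinates
$(\al_i,\be_i)\in\C^{2g_i-1}\times\C^{g_i-2}$ in which the hyperelliptic involution negates
$\be_i$, and $\tau_i$ induces an embedding of the quotient. Otherwise, $\tau_i$ is an
embedding; we then call the coordinates $\al_i$ and omit~$\be_i$. In both cases,
the entries of $\tau_i-\Om_i$ generate the same ideal as those of $\al_i$ and
$\be_i\otimes\be_i$, and
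$$\tau_i(\ep^2\al_i,\ep\be_i)=\Om_i+\ep^2\lambda_i(\al_i,\be_i)+O(\ep^4).$$
Here $\lambda_i$ is an injective linear function of $(\al_i,\be_i\otimes\be_i)$,
and its image is~$Y_i$.

(T3) {\it Plumbing formula}; see Corollary~2 in~\cite{Y}.
Suppose $C$ and $C'$ are smooth framed curves with vectors of normalized differentials
$\om$ and $\om'$, and $z$ and $z'$ are local coordinates centered at points of $C$ and~$C'$.
With $\kappa=-2\pi\sqrt{-1}$, the curve obtained by gluing along $zz'=t$ has period matrix
$$\begin{pmatrix}\tau(C)&\kappa t\,\om(\partial_z)\otimes\om'(\partial_{z'})\\
\kappa t\,\om'(\partial_{z'})\otimes\om(\partial_z)&\tau(C')\end{pmatrix}+O(t^2).$$

Let $\Sigma\in\tau^{-1}(\Om)$ and let $T$ be its dual tree. We identify the vertices of
positive genus with $[r]$ and call them {\it terminals}. By stability, every other vertex
has valence at least~$3$. Near $\Sigma$, we use plumbing coordinates $(b,t)$ on~$\T$;
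see Chapter~XI in~\cite{ACG}. Here $b$ is a point of the stratum of curves with dual
tree~$T$, and $t_e$ is the gluing parameter at the edge~$e$.
We write $b=(\al,\be,\gamma)$, where $(\al_i,\be_i)$ are the moduli of the $i$-th terminal
and $\gamma$ records the positions of the nodes.
On each rational component we choose an affine coordinate $x$ which is finite at the
nodes, and always use its translates as the local coordinates at the nodes.

If $i\ne j$ are terminals, let $[i,j]$ be the path between them and put
$t_{ij}=\prod_{e\in[i,j]}t_e$. We say that $i$ and $j$ are {\it neighbors} if $[i,j]$
contains no other terminal. Let $\om_{i,j}\in\C^{g_i}-\{0\}$ be the value of the normalized
differentials of the $i$-th terminal on $\partial_z$ at the node leading toward~$j$.
If $v$ is a rational vertex, let $x_{v,i}$ be the coordinate of its node leading toward~$i$.

\begin{lmm}
\label{period_lmm}
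(1) If $i\ne j$, then $\tau_{ij}=t_{ij}f_{ij}(b,t)$ with $f_{ij}$ holomorphic.
If $i$ and $j$ are neighbors,
$$f_{ij}(b,0)=\kappa\,\om_{i,j}\otimes\om_{j,i}\prod_v\frac{-1}{(x_{v,i}-x_{v,j})^2}\ne0,$$
where $v$ runs over the interior vertices of $[i,j]$.\\
(2) The entries of $\tau_{ii}-\tau_i(\al_i,\be_i)$ lie in the ideal generated by the
products $t_et_{ij}$, where $e$ is any edge and $j\ne i$.
\end{lmm}

Complete plumbing expansions are given in~\cite{HN}. The monomials $t_{ij}$ appear in the
study of product loci in~\cite{COP}, and the resulting orders of vanishing along arcs are
used in~\cite{CO}. We deduce Lemma~\ref{period_lmm} directly from~(T3) in
Subsection~\ref{period_subs}.

Let $\Y$ be the closure of
$$\big\{(y,\ep):\ep\in\C^*,~\Om+\ep^2y\in\J_g\big\}$$
in the domain $\{\Om+\ep^2y\in\fH_g\}$. This is the deformation to the normal cone of
Section~5.1 in~\cite{Fu}, after the base change $\ep\mapsto\ep^2$.
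Thus, the subspace $\Y_0$ defined by $\ep=0$ is the scheme $\TC_\Om\J_g$, which has pure
dimension $3g-3$. Let $\X$ be the normalization of the closure of
$$\big\{(\Sigma,y,\ep)\in\T\times\Y:\ep\ne0,~\tau(\Sigma)=\Om+\ep^2y\big\}
\cong\T\times\C^*,$$
and let $\X_0\subset\X$ be the locus $\ep=0$. By~(T1), the projection $\phi:\X\lra\Y$ is
proper and surjective of degree~$2$. Therefore,
\begin{equation}\label{push_e}
\phi_*\dv(\ep)=2\,[\TC_\Om\J_g].
\end{equation}

If $H$ is a hypertree on $[r]$, let $T_H$ be its incidence tree, with each block of
cardinality $2$ and its two edges replaced by a single edge. Put $n_e=2$ for these new
edges and $n_e=1$ for the others. Suppose $\Sigma\in\tau^{-1}(\Om)$ has dual tree~$T_H$.
In the plumbing coordinates at $\Sigma$, we substitute
\begin{equation}\label{subst_e}
\al=\ep^2\al',\qquad\be=\ep\be',\qquad t_e=\ep^{n_e}t_e',\quad t_e'\ne0.
\end{equation}
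Let $U_\Sigma$ be the resulting manifold with coordinates $(\al',\be',\gamma,t',\ep)$.
By Lemma~\ref{period_lmm} and~(T2), $y=(\tau-\Om)/\ep^2$ is holomorphic on $U_\Sigma$.
We thus obtain a map $U_\Sigma\lra\X$. Along $\ep=0$,
\begin{equation}\label{chart_e}
y_{ii}=\lambda_i(\al_i',\be_i'),\qquad
y_{ij}=\begin{cases}
\kappa\,t'_B\,\om_{i,j}\otimes\om_{j,i},&\text{if }B=\{i,j\}\in H;\\[.5ex]
-\kappa\,\dfrac{t'_{B,i}\om_{i,j}\otimes t'_{B,j}\om_{j,i}}{(x_{B,i}-x_{B,j})^2},
&\text{if }i,j\in B\in H,~|B|\ge3;\\[1.5ex]
0,&\text{if $i$ and $j$ share no block}.
\end{cases}
\end{equation}
These formulas determine $(\al',\be',t')$ from $(\gamma,y)$ up to finitely many choices.
The map $U_\Sigma\lra\X$ thus has finite fibers and is injective for $\ep\ne0$.
Since $\X$ is normal of the same dimension, this map is an open embedding.

Let $\N_\Sigma\subset\X_0$ be the set of points of $U_\Sigma$ which have $\ep=0$ and lie
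over~$\Sigma$. Let $\N_H$ be the disjoint union of the sets $\N_\Sigma$ over all
$\Sigma\in\tau^{-1}(\Om)$ with dual tree~$T_H$. At every point of $\N_H$, the space $\X$ is
smooth and $\ep$ is a coordinate.

\subsection{Outline of Proofs of Theorems~\ref{cone_thm} and~\ref{mult_thm}}
\label{outline_subs}

The two theorems rest on the following statements, whose proofs occupy
Subsections~\ref{cones_pf_subs} and~\ref{prp_subs}.

\begin{prp}
\label{main_prp}
If $H$ is an admissible hypertree, $\dim(Y\times Z_H)=3g-3$.
There is an algebraic set $R$ of symmetric matrices, with $\dim R<3g-3$, such that every
point of $\X_0$ not lying over $R$ belongs to $\N_H$ for an admissible hypertree~$H$.
\end{prp}

\begin{lmm}
\label{strata_lmm}
The cone $P_S$ is the disjoint union of the sets $\prod_{B\in H}P_B^\circ$ over the
hyperforests $H$ on~$S$, where $y_{ij}=0$ if $i$ and $j$ share no block.
\end{lmm}

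\begin{lmm}
\label{div_lmm}
If $|S|\ge3$ and $i,j\in S$ are distinct, the divisor of $y_{ij}$ on the cycle $\bP_S$ is
$$2\sum_{(k,A,B)}\bP_A\times\bP_B,$$
where $k\in S-\{i,j\}$, $A\cup B=S$, $A\cap B=\{k\}$, $i\in A$, and $j\in B$.
\end{lmm}

We begin with Theorem~\ref{cone_thm}. By Proposition~\ref{main_prp} and~\eqref{chart_e},
every component of $\Y_0$ is of the form $Y\times Z_H$ with $H$ admissible.
Let $y$ be a general point of such a variety. Its nonzero entries determine $H$.
Thus, these varieties are distinct, and $\phi^{-1}(y,0)\subset\N_H$.
Since $\ep$ is a coordinate along $\N_H$, the coefficient of $[Y\times Z_H]$
in~\eqref{push_e} is the cardinality of this fiber. By~(T1) and~\eqref{chart_e},
a point of the fiber is specified by

${}\quad$ (i) the sign of the framing of each non-hyperelliptic $C_i$ with $g_i\ge3$;\\
${}\quad$ (ii) the sign of $\be_i'$ for each hyperelliptic $C_i$ with $g_i\ge3$;\\
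${}\quad$ (iii) one of two conjugate positions of the node for each $i\in B\in H$
with $C_i$ hyperelliptic;\\
${}\quad$ (iv) one of two points of $N_B$ for each block $B$ with $|B|\ge3$.

The remaining data are determined by $y$; the node of an elliptic terminal is taken as its
origin. All choices occur, since for a general $y$ the nodes prescribed on $C_i$ by
different blocks are distinct. The fiber thus has $2^{n(H)}$ points, and
Theorem~\ref{cone_thm} follows from~\eqref{push_e}.

We turn to Theorem~\ref{mult_thm}. The multiplicity is the degree of the tangent cone.
By Theorem~\ref{cone_thm} and~\eqref{bZ_e},
\begin{equation}\label{sum_e}
\mult_\Om\J_g=2^{|\{i:g_i\ge3\}|-1}\deg Y\cdot\sum_H\prod_{B\in H}\deg\bZ_B.
\end{equation}
The torus $(\C^*)^S$ acts on the coordinate line of $y_{ij}$ with weight
$\theta_i+\theta_j$. Let $[\bP_S]\in\mathbb Z[\theta_i:i\in S]$ be the equivariant class of
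$\bP_S$, and let
$$V_S(\theta)=[\bP_S]\Big/\prod_{\{i,j\}\subset S}(\theta_i+\theta_j)$$
be its equivariant multiplicity; see Section~4 in~\cite{B}.
This is a symmetric function. We have $(\theta_i+\theta_j)V_{\{i,j\}}=1$, while
Lemma~\ref{div_lmm} gives
\begin{equation}\label{rec_e}
(\theta_i+\theta_j)V_S=2\sum_{(k,A,B)}V_AV_B\qquad\text{if }|S|\ge3.
\end{equation}

Let $\C^*$ act on each $L_i\lra M_B$ with weight $s$, and so on $W_B$ with weight~$2s$.
Put $a_i=-c_1(L_i)$. The equivariant class in $M_B\times W_B$ of the cycle with fiber
$\bP_B$ is its class in $E_B$ times the Euler class of $W_B/E_B$, i.e.
$$(2s)^{\dim W_B}\,V_B\big((s-a_i)_{i\in B}\big).$$
Its integral over $M_B$ is the class of $\bZ_B$, which is $\deg\bZ_B$ times a power
of~$2s$. We set $s=\frac12$. For $\ell'+m'\ge2$, let $v_{\ell',m'}$ be the coefficient of
$a_1\cdots a_{m'}$ in the Taylor series of
$$V_{[\ell'+m']}\big(\tfrac12-a_1,\ldots,\tfrac12-a_{m'},\tfrac12,\ldots,\tfrac12\big).$$
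If $B$ contains $\ell'$ indices with $g_i=1$ and $m'$ others, we obtain
\begin{equation}\label{degZ_e}
\deg\bZ_B=v_{\ell',m'}\prod_{i\in B,\,g_i\ge2}\chi_i,
\qquad\text{where}\quad\chi_i=2g_i-2.
\end{equation}

In order to solve the recursion, we put
$$F=\sum_{\ell'+m'\ge2}v_{\ell',m'}\frac{q_0^{\ell'}q_1^{m'}}{\ell'!\,m'!},\qquad
G(a,b)=F_{00}+F_{01}(a+b)+F_{11}ab,$$
where the subscripts denote derivatives in $q_0$ and $q_1$, and $a^2=b^2=0$.
In~\eqref{rec_e}, take $\theta_i=\frac12-a$ and $\theta_j=\frac12-b$, and sum over the
remaining indices. The two possible types of the index $k$ give
$$(1-a-b)\,G(a,b)=1+2\Big(q_0+q_1\frac{\partial}{\partial c}\Big)
\big(G(a,c)G(c,b)\big)\Big|_{c=0}.$$
The coefficients of $1$, $a$, and $ab$ in this identity are
\begin{equation}\label{system_e}
\begin{split}
F_{00}&=1+2q_0F_{00}^2+4q_1F_{00}F_{01},\\
F_{01}-F_{00}&=2q_0F_{00}F_{01}+2q_1\big(F_{01}^2+F_{00}F_{11}\big),\\
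F_{11}-2F_{01}&=2q_0F_{01}^2+4q_1F_{01}F_{11}.
\end{split}
\end{equation}
They determine the three series degree by degree. We claim that the solution is
\begin{equation}\label{sol_e}
F_{00}=\frac1p,\qquad F_{01}=\frac1{ph},\qquad F_{11}=\frac{1+p}{ph^2}.
\end{equation}
Indeed, substitute these series and $2q_1=h(p-h)$ into~\eqref{system_e}, and multiply the
equations by $p^2$, $p^2h$, and $p^2h^2$, respectively. They become
\begin{gather*}
p=p^2+2q_0+2(p-h),\qquad p-ph=2q_0+(2+p)(p-h),\\
p+p^2-2ph=2q_0+2(1+p)(p-h).
\end{gather*}
Each of them is equivalent to $2q_0=2h-p-p^2$. By~\eqref{ph_e} and~\eqref{sol_e},
$$dF_1=F_{01}\,dq_0+F_{11}\,dq_1
=-\frac{dp}{2h}+\Big(\frac{1+p}{2h^2}-\frac1h\Big)dh=d\Phi.$$
Both $F_1$ and $\Phi$ vanish at the origin, so $F_1=\Phi$.

If $m=0$, the only admissible hypertree is $\{[g]\}$, and~\eqref{sum_e} equals
$\frac12v_{g,0}$. For $q_1=0$, we have $h=p$ and $2q_0=p-p^2$. Thus,
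$$F_{00}(q_0,0)=\frac{2}{1+\sqrt{1-8q_0}}=\sum_{n\ge0}\frac{(2n)!}{n!\,(n+1)!}(2q_0)^n.$$
The term $n=g-2$ gives $v_{g,0}=2^{g-2}(2g-4)!/(g-1)!$, which proves~\eqref{diag_e}.

Suppose $m\ge1$, say $g_1\ge2$. Let $\chi=\sum_i\chi_i=2(g-r)$. In each block of an
admissible hypertree, call the element closest to $1$ its parent. A parent has genus at
least~$2$. Removing the parent from each block yields a partition $D_1,\ldots,D_n$ of
$[r]-\{1\}$. Conversely, an admissible hypertree with this partition is a choice of
a parent of genus at least $2$ for each part, such that the induced graph on
$\{1\},D_1,\ldots,D_n$ is a tree directed toward~$\{1\}$. By the weighted form of Cayley's
formula, the sum over these choices of the products of the $\chi_i$ of the parents is
$\chi_1\chi^{n-1}$. Each $i\ne1$ lies in exactly one block of which it is not the parent.
Therefore, by~\eqref{degZ_e} and the exponential formula,
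$$\sum_H\prod_{B\in H}\deg\bZ_B
=\frac{\prod_{g_i\ge2}\chi_i}{\chi}\sum_{\{D_1,\ldots,D_n\}}
\prod_{k=1}^n\chi\,v_{\ell(D_k),m(D_k)+1}
=\frac{\prod_{g_i\ge2}\chi_i}{\chi}\cdot
\frac{\partial^{\,r-1}e^{\chi F_1}}{\partial q_0^{\,\ell}\,\partial q_1^{\,m-1}}(0,0),$$
where $\ell(D)$ and $m(D)$ count the two types of indices in~$D$.
Since $\mu_i=2\chi_i\deg Y_i$ if $g_i\ge3$ and $\mu_i=\chi_i$ if $g_i=2$,
the formula~\eqref{mult_e} now follows from~\eqref{sum_e}.

\section{Proofs of Structural Results}
\label{pf_sec}

\subsection{Proofs of Lemmas~\ref{strata_lmm} and~\ref{div_lmm}}
\label{cones_pf_subs}

Suppose $(k,A,B)$ and $i,j$ are as in Lemma~\ref{div_lmm}. We use the
coordinates~\eqref{u_e} on $N_A$ and $N_B$, normalized by $u_i=0$ and $u_j=0$.
Let $U\subset N_A\times N_B\times\C$ be the open subset defined by
$$1+\zeta(u_a-u_b)\ne0\qquad\forall\,a\in A-\{k\},~b\in B-\{k\},$$
where $\zeta$ is the coordinate on~$\C$. Replacing $u_a$ by $u_a+1/\zeta$ for all
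$a\in A-\{k\}$ identifies $U-\{\zeta=0\}$ with~$N_S$. The map $N_S\lra P_S$ extends to
a morphism $\pi:U\lra P_S$, because
\begin{equation}\label{cross_e}
y_{ab}=y_{ak}\,y_{bk}\bigg(\frac{\zeta}{1+\zeta(u_a-u_b)}\bigg)^{\!2}
\qquad\forall\,a\in A-\{k\},~b\in B-\{k\}.
\end{equation}
Setting $\zeta=0$, we find that $P_A\times P_B\subset P_S$.

A hypertree with more than one block splits at some $k$ into hypertrees on two such sets
$A$ and~$B$. By induction, $\prod_{B\in H}P_B\subset P_S$ for every hypertree~$H$.
The same holds for hyperforests: they can be completed to hypertrees by adding blocks of
cardinality~$2$, and $0\in P_{\{i,j\}}=\C$.

Conversely, suppose $y\in P_S$ is the limit of a sequence in~$P_S^\circ$. Let $\Gamma$ be
the graph of its nonzero coordinates, and let $a,k,b$ be consecutive vertices of a cycle
in~$\Gamma$. For each edge $\{l,l'\}$ of the path from $a$ to $b$ along the cycle which
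avoids~$k$, the quantity
$$(u_l-u_{l'})^2=y_{lk}\,y_{l'k}/y_{ll'}$$
stays bounded along the sequence. Thus, so does $u_a-u_b$. By~\eqref{u_e}, $y_{ab}\ne0$
in the limit. Omitting any vertex from a cycle of length at least $4$ therefore leaves
a cycle. By induction on the length, every cycle spans a clique.
The maximal $2$-connected subgraphs and the bridges of $\Gamma$ are thus cliques, and their
vertex sets form a hyperforest~$H$. For $B\in H$, the coordinates of $y$ indexed by $B$
are nonzero and form a point of $P_B$. This point lies in $P_B^\circ$ by~\eqref{rank_e}.
This proves Lemma~\ref{strata_lmm}.

If a hyperforest $H$ on $S$ has $n_0$ connected components, then
$\sum_{B\in H}(|B|-1)=|S|-n_0$. Its stratum thus has dimension $2|S|-2n_0-|H|$.
For $|S|\ge3$, the strata of codimension one are therefore given by the hypertrees with two
blocks. The components of the zero set of $y_{ij}$ are then precisely the products
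$P_A\times P_B$ listed in Lemma~\ref{div_lmm}.

Fix one of them. Let $O\subset P_S$ be the affine open subset where the coordinates indexed
by pairs in $A$ and by pairs in $B$ are nonzero. The coordinate ring of $U$ is generated by
$$y_{lk}^{\pm1},\qquad(u_l-u_{l'})^{\pm1},\qquad\frac{\zeta}{1+\zeta(u_a-u_b)},$$
where $l,l'$ are both in $A-\{k\}$ or both in $B-\{k\}$, and $a,b$ are as
in~\eqref{cross_e}. Indeed, the last function is $\zeta$ for $(a,b)=(i,j)$, and
$$\frac1{1+\zeta(u_a-u_b)}=1-(u_a-u_b)\,\frac{\zeta}{1+\zeta(u_a-u_b)}.$$
By~\eqref{u_e} and~\eqref{cross_e}, the square of each generator is the pullback of a
regular function on~$O$. Thus, $\pi:U\lra O$ is finite, and $\pi_*[U]=\bP_S|_O$.
Since $\pi^*y_{ij}=y_{ik}y_{jk}\zeta^2$, the projection formula shows that the divisor of
$y_{ij}$ on $\bP_S|_O$ is
$$\pi_*\big(2[N_A\times N_B]\big)=2\,(\bP_A\times\bP_B)\big|_O.$$
This proves Lemma~\ref{div_lmm}.

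\subsection{Proof of Lemma~\ref{period_lmm}}
\label{period_subs}

If $t_e=0$ for some $e\in[i,j]$, the plumbed curve has a node which separates the cycles
of the $i$-th terminal from those of the $j$-th. Thus, $\tau_{ij}$ vanishes there.
It follows that $\tau_{ij}$ is divisible by~$t_{ij}$.

Suppose $i$ and $j$ are neighbors. We restrict to the subspace where $t_e=0$ for all
$e\notin[i,j]$. The relevant component of the plumbed curve then consists of the two
terminals joined through a chain of spheres. A sphere in the chain can be eliminated,
because for $\de\ne0$
$$zx=t_1,\quad(x+\de)z'=t_2\qquad\Longrightarrow\qquad
\Big(z+\frac{t_1}{\de}\Big)\Big(z'-\frac{t_2}{\de}\Big)=-\frac{t_1t_2}{\de^2}.$$
We eliminate the spheres one at a time. The component is then obtained by gluing the two
terminals directly along
$$(z-z_0)(z'-z_0')=t^*,\qquad\text{where}\quad
t^*=t_{ij}\bigg(\prod_v\frac{-1}{(x_{v,i}-x_{v,j})^2}+O(t)\bigg).$$
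Here $z_0$ and $z_0'$ are holomorphic in $(b,t)$ and vanish at $t=0$.
The period matrix of this gluing is holomorphic in $(b,z_0,z_0',t^*)$.
Thus, (T3) gives the formula for $f_{ij}(b,0)$. It also shows that the restriction of
$$\Delta=\tau_{ii}-\tau_i(\al_i,\be_i)$$
to our subspace is divisible by~$t_{ij}^2$.

Let $\mathcal I$ be the ideal generated by the $t_{ij}$, where $j$ runs over the neighbors
of~$i$. It is radical, since its generators are square-free monomials. On its zero set, the
component containing the $i$-th terminal is obtained by plumbing trees of spheres to that
terminal. The gluing maps are M\"obius transformations of the local coordinates. Thus,
a sphere at a leaf of such a tree only refills the disk removed from the adjacent component.
By induction, the plumbed component is the $i$-th terminal itself, with the same framing.
Hence, $\Delta$ vanishes on the zero set of $\mathcal I$, and
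$$\Delta=\sum_jt_{ij}\Delta_j$$
with $\Delta_j$ holomorphic. On the subspace of the previous paragraph, only the $j$-th
term survives. As it is divisible there by $t_{ij}^2$, we have $\Delta_j(b,0)=0$.
This is the second statement of the lemma.

\subsection{Proof of Proposition~\ref{main_prp}}
\label{prp_subs}

Let $H$ be a hyperforest on $[r]$ with $n_0$ connected components, and let $k_i$ be the
number of blocks containing~$i$. Since $\dim Y=3g-3r+\ell$, \eqref{ZBdim_e} gives
$$\dim(Y\times Z_H)=3g-3n_0+\sum_{g_i=1}(1-k_i).$$
At most $n_0$ indices have $k_i=0$. If $n_0\ge2$, the dimension is thus at most $3g-4$.
If $n_0=1$, then $k_i\ge1$ whenever $g_i=1$. In this case, the dimension is at most $3g-3$,
with equality if and only if $H$ is admissible.

Let $R$ be the union of the following sets:

${}\quad$ (a) $Y\times Z_H$, where $H$ is a hyperforest which is not an admissible
hypertree;\\
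${}\quad$ (b) the locus in $Y\times Z_H$, with $H$ admissible, where the matrix
$(y_{ij}\,|\,y_{ij'})$ has rank at most $1$ for some pairs $\{i,j\}$ and $\{i,j'\}$
contained in different blocks.

In~(b), $g_i\ge2$, so $K_i$ is not contained in a line and the locus is a proper closed
subset. Thus, $\dim R<3g-3$.

Let $\eta\in\X_0$ be any point, lying over $\Sigma\in\tau^{-1}(\Om)$ and over a matrix~$y$.
Choose a holomorphic disk in $\X$ centered at $\eta$ such that, away from the center,
$\ep\ne0$ and the curve is smooth. We write $\ord$ for the order of vanishing at the center
and put $\de=2\ord\ep$. We assign the length $\ord t_e>0$ to each edge $e$ of the dual tree
$T$ of $\Sigma$, and denote the resulting distance by~$\rho$.

All entries of $\tau-\Om$ have order at least~$\de$. By Lemma~\ref{period_lmm}(1),
$\ord\tau_{ij}\ge\rho(i,j)$, with equality for neighbors. Thus, $\rho(i,j)\ge\de$ for
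neighbors, and so $\rho(i,j)\ge2\de$ for all other pairs of distinct terminals.
It follows that, for $i\ne j$,
\begin{equation}\label{supp_e}
y_{ij}\ne0\qquad\Longleftrightarrow\qquad\rho(i,j)=\de.
\end{equation}
By Lemma~\ref{period_lmm}(2), $\tau_{ii}-\tau_i$ has order greater than~$\de$.
Together with~(T2), this gives
\begin{equation}\label{albe_e}
\ord\al_i\ge\de,\qquad\ord\be_i\ge\de/2,\qquad y_{ii}\in Y_i.
\end{equation}

Let $T_i\subset T$ be the closed ball of radius $\de/2$ around the terminal~$i$.
Two balls $T_i$ and $T_j$ meet if and only if $\rho(i,j)=\de$, and then only at the midpoint
of~$[i,j]$. To each point $c\in T$ lying in at least two balls, we assign the block
$B=\{i:c\in T_i\}$, and we write $c=c_B$. These blocks form a hyperforest~$H$.
Indeed, given a cycle in the incidence graph, we could join consecutive points $c_B$ by
segments inside the balls and obtain a closed path in $T$ without backtracking.
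By~\eqref{supp_e}, $y_{ij}\ne0$ if and only if $i$ and $j$ share a block.

Fix $B\in H$. The segments $[i,c_B]$ with $i\in B$ have length $\de/2$, meet only at $c_B$,
and contain no terminal other than~$i$. Let $\nu_{B,i}\in C_i$ be the node at which
$[i,c_B]$ starts. If $|B|\ge3$, then $c_B$ is a rational vertex. In the formula of
Lemma~\ref{period_lmm}(1) for $\tau_{ij}/\ep^2$, we group the factors from $[i,c_B)$ with
one factor of $1/\ep$, and likewise for~$j$. In the limit, this gives
\begin{equation}\label{factor_e}
y_{ij}=\frac{\xi_{B,i}\otimes\xi_{B,j}}{(x_{c_B,i}-x_{c_B,j})^2}
\qquad\forall\,i,j\in B,~i\ne j,
\end{equation}
where $\xi_{B,i}\in K_i-\{0\}$ lies over the canonical image of~$\nu_{B,i}$.
If $|B|=2$, then $y_{ij}=\xi_{B,i}\otimes\xi_{B,j}$ for vectors of the same kind.
Thus, $y\in Y\times Z_H$.

Suppose now that $y\notin R$. By~(a), $H$ is an admissible hypertree. The union of the
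segments $[i,c_B]$ is then connected and contains all terminals. It is all of $T$,
because every leaf of $T$ is a terminal. By~(b), the nodes $\nu_{B,i}$ for different blocks
$B\ni i$ are distinct. Thus, the segments meet only at their endpoints.
A rational vertex has valence at least~$3$. Hence, no segment has a vertex in its interior,
and $c_B$ is not a vertex if $|B|=2$. This means that
$$T=T_H\qquad\text{and}\qquad\ord t_e=n_e\ord\ep\quad\forall\,e.$$
By this and~\eqref{albe_e}, the functions $\al'$, $\be'$, and $t_e'$ of~\eqref{subst_e}
extend over the center of the disk, with $t_e'\ne0$. Therefore,
$\eta\in\N_\Sigma\subset\N_H$, as claimed.

\subsection{Proof of Theorem~\ref{diag_thm}}
\label{diag_subs}

If $r=g$, Theorem~\ref{cone_thm} gives
$$[\TC_\Om\J_g]=[\C^g\times P_{[g]}].$$
In particular, the cone is generically reduced.
Statement~(1) follows from Lemma~\ref{strata_lmm} and~\eqref{rank_e}.

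For~(2), let $\Lambda\cong\C^g$ be the space of matrices supported on the edges of a fixed
cycle of length~$g$. By~(1), $\Lambda$ meets the tangent cone in the union of its
coordinate hyperplanes. A polynomial of degree less than $g$ which vanishes on this union
vanishes on all of~$\Lambda$. So does every term of~\eqref{poincare_e}, since each is
a product over a cycle of length~$4$.

For~(3), note that $\J_3$ is smooth, while the tangent cone of $\J_4$ is a generically
reduced hypersurface and is therefore reduced. Suppose $g\ge5$. Choose $A\cup B=[g]$ with
$A\cap B=\{k\}$ and $|A|,|B|\ge3$. Fix a matrix $y\in P_A^\circ\times P_B^\circ$ with zero
diagonal, and let $\mathcal F=\phi^{-1}(y,0)$, with the reduced structure.
This is a compact space on which $\iota$ acts. We first show that $\mathcal F/\iota$ is
disconnected.

Fix distinct $i,i'\in A-\{k\}$, and fix $j\in B-\{k\}$. We apply the analysis of
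Subsection~\ref{prp_subs} to a point of $\mathcal F$, lying over a curve~$\Sigma$.
Here $H=\{A,B\}$, so the dual tree is again the union of the segments constructed there.
Only $[k,c_A]$ and $[k,c_B]$ can overlap. Thus, $C_i$ is a tail of $\Sigma$, attached by
an edge $e$ to the rational component~$c_A$. This component has $|A|$ nodes.
By~\eqref{factor_e}, its isomorphism class as a pointed curve depends only on~$y$.

Let $D_i\subset\T$ be the divisor of curves with an elliptic tail carrying the $i$-th pair
of cycles. Near $\Sigma$, it is given by $t_e=0$. Its normal bundle is the product of the
tangent lines to the two branches at the node. Over $\mathcal F$, the framed tail and the
pointed component $c_A$ are constant and have no automorphisms. This trivializes the
pullback of $\mathcal O(D_i)$ to~$\mathcal F$. The involution $\iota$ changes the
identification of the tail with $C_i$ by $-1$, and so it negates this trivialization.

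By Lemma~\ref{period_lmm}(1), $(t_e/\ep)^2$ is a unit times $y_{ii'}y_{ik}/y_{i'k}$
near each point of~$\mathcal F$. Since $\X$ is normal, $t_e/\ep$ is holomorphic and nonzero
there. The canonical section of $\mathcal O(D_i)$, divided by $\ep$, thus defines
a holomorphic function
$$s_i:\mathcal F\lra\C^*\qquad\text{with}\quad s_i\circ\iota=-s_i.$$
We define $s_j$ in the same way, using~$B$. The ratio $s_i/s_j$ is $\iota$-invariant.
It is locally constant, because $\mathcal F$ is compact. By~\eqref{chart_e}, $\mathcal F$
contains a point of $\N_H$ for $H=\{A,B\}$. Negating the coordinates $t'_{A,l}$ for all
$l\in A$ gives another point of $\mathcal F$, at which $s_i/s_j$ has the opposite value.
Thus, $\mathcal F/\iota$ is disconnected.

Since $\phi$ is proper, $(y,0)$ has a neighborhood $O$ in $\Y$ whose preimage is a disjoint
union of two $\iota$-invariant open subsets, both meeting~$\mathcal F$.
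Their images $O'$ and $O''$ are closed analytic subsets of $O$ which cover $O$,
and both contain $(y,0)$. For each curve $\Sigma$ as above, every edge lies on a path
$[l,l']$ with $y_{ll'}\ne0$. If $O$ is small, Lemma~\ref{period_lmm}(1) thus implies that
all points of $\phi^{-1}(O)$ with $\ep\ne0$ correspond to smooth curves.
By~(T1), the fibers of $\phi$ through such points are $\iota$-orbits.
Hence, $\ep$ vanishes on $O'\cap O''$.

For $n\ge0$, let $f_n$ be the function on $O-\Y_0$ equal to $0$ on $O'$ and to $\ep^n$
on~$O''$. By the Nullstellensatz, some power of $\ep$ lies in the sum of the ideals of
$O'$ and $O''$ at $(y,0)$. Thus, some $f_n$ extends holomorphically near this point.
Take the least such~$n$. By continuity, $n\ge1$, and the extension vanishes at all nearby
points of~$\Y_0$. If $\Y_0$ were reduced, $f_n$ would be divisible by $\ep$, and $f_{n-1}$
would extend as well. Therefore, $\Y_0=\TC_\Om\J_g$ is not reduced.

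\end{document}
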